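\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title{Sharp Threshold for the Stochastic Sandpile on $\mathbb{Z}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{stochastic sandpile, critical density, density conjecture, self-organized criticality}

\begin{abstract}
We show that the Stochastic Sandpile Model on $\Z$ has the same critical density for all i.i.d.\ starting configurations with unstable sites, and that this density lies between $3/4$ and $39/40$. It equals the limiting stationary density of the driven-dissipative chain, which proves the density conjecture for this model in dimension one. On $\Z^d$ we give explicit bounds showing that the critical density tends to $1/2$ as $d\to\infty$.
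\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Bak, Tang and Wiesenfeld \cite{BTW87} proposed sandpiles as systems that find their own critical point. The Stochastic Sandpile Model (SSM), the abelian form of a model of Manna \cite{Man91,Dha99}, is expected to do so universally: its critical density should not depend on how the particles are initially placed, and a slowly driven finite system should settle at that density. We prove both statements on $\Z$, the first for independent starting configurations. We also bring the rigorous upper bound on the critical density to within $0.03$ of its simulated value.

In the SSM on $\Z^d$, site $x$ holds $\eta_t(x)\in\N=\{0,1,\dots\}$ particles at time $t$. Each site with two or more particles topples at rate one, sending two particles to independent uniformly chosen neighbors. The system \emph{locally fixates} if every site topples finitely often, and otherwise it \emph{stays active}.

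Let $\mu_c=\mu_c(\Z^d)$ be the density separating these behaviors when $\eta_0$ is i.i.d.\ Poisson. Rolla and Sidoravicius \cite{RS12} showed that $1/4\le\mu_c(\Z)\le1$, and Podder and Rolla \cite{PR21} raised the lower bound to $1/2$. Hoffman, Hu, Richey and Rizzolo \cite{HHRR22} proved that $\mu_c(\Z)\le1-e^{-2\times10^5}$, and their bound covers every i.i.d.\ law that produces unstable sites. To our knowledge these are the best previous bounds on $\Z$, where simulations give $\mu_c\approx0.9489$ \cite{DAM01}. Our main result improves both and shows that there is a single threshold.

\begin{theorem}\label{thm:main}
There is a constant $\rho_*\in[3/4,\,39/40]$ such that the following hold for the SSM on $\Z$ started from a configuration $\eta_0$ of finite mean $\mu$.
\begin{enumerate}[(a)]
\item If $\eta_0$ is i.i.d., $\P(\eta_0(0)\ge2)>0$ and $\mu>\rho_*$, then the system stays active a.s.
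\item If $\eta_0$ is stationary and ergodic and $\mu<\rho_*$, then the system locally fixates a.s.
\end{enumerate}
In particular, $0.75\le\mu_c(\Z)=\rho_*\le0.975$.
\end{theorem}

The same constant governs the finite version of the model. The \emph{driven-dissipative chain} on a finite set $V$ repeatedly adds a particle at a uniform site and stabilizes, discarding the particles that leave $V$. Let $\pi_V$ be its stationary law on $\{0,1\}^V$, and let $S_n$ be the number of particles in a sample from $\pi_{\{1,\dots,n\}}$. The \emph{density conjecture} asserts that the stationary density converges to $\mu_c$. It fails for deterministic sandpiles on several graphs \cite{FLW10}, and it is stated as a conjecture for the SSM in \cite{CF26,CKSU26}.

\begin{theorem}\label{thm:density}
As $n\to\infty$, $S_n/n\to\mu_c(\Z)$ in probability.
\end{theorem}

For $d\ge2$, Sidoravicius and Teixeira \cite{ST17} proved that $\mu_c>0$. Campailla, Forien and Taggi \cite{CFT24} proved that $\mu_c<1$, without giving a numerical bound. Part of our argument works in every dimension.

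\begin{theorem}\label{thm:highd}
Let $d\ge2$ and
\[
\bar\rho_d:=\min\Big\{0.82,\ \frac12+\sqrt{\frac{\log2}{2d}}\Big\}.
\]
On $\Z^d$, part (a) of Theorem \ref{thm:main} holds with $\bar\rho_d$ in place of $\rho_*$, and part (b) holds with $1/2$ in place of $\rho_*$. In particular, $\mu_c(\Z^d)\to1/2$ as $d\to\infty$.
\end{theorem}

The limit agrees with the stationary density on the complete graph \cite{CF26}. We do not prove that there is a single threshold when $d\ge2$.

Several of our ideas come from Activated Random Walk (ARW). Hoffman, Johnson and Junge \cite{HJJ24} proved the density conjecture for ARW on $\Z$; see \cite{For25} for a second proof and \cite{FHJ26} for the analogue of Theorem \ref{thm:main}(a). From \cite{HJJ24} we take the plan of building stable odometers greedily and then excluding denser outcomes by coarse-graining. We carry it out directly on blocks of the sandpile, without their layer percolation. Summing a single block estimate over particle flows goes back to \cite{BGH18} and is also the method of \cite{HHRR22}. The lower bound in Theorem \ref{thm:highd} uses the weak stabilization of Stauffer and Taggi \cite{ST18}, which was adapted to the SSM in \cite{CFT24}.

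The explicit upper bounds come from a different argument, a first moment count of odometers in which parity constraints cost a factor $1/2$ per site. Throughout we rely on the half-topplings of \cite{RS12} and on the exact sampling theorem of Campailla and Forien \cite{CF26}, which extends work of Levine and Liang \cite{LL21} on ARW. The next section sets up these tools and outlines the proofs.

\section{Setup and outline}\label{sec:setup}

\subsection{Sandpile dynamics and half-topplings}

Each site $x\in\Z^d$ carries a stack of \textbf{instructions} $(\xi^x_j)_{j\ge1}$, which are independent uniform neighbors of $x$. A \textbf{half-toppling} at $x$ moves one particle according to the first unused instruction there. An \textbf{odometer} is a function $u:\Z^d\to\N$; functions on subsets are extended by zero. Performing $u(x)$ half-topplings at each $x$ turns a configuration $\eta:\Z^d\to\Z$ into $\eta+\Phi u$, where
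\[
\Phi u(y):=\sum_{x\sim y}\#\{j\le u(x):\xi^x_j=y\}-u(y).
\]
We write $\eta(A)=\sum_{x\in A}\eta(x)$, and $|\tau|$ for the total mass of $\tau$.

A \textbf{rule} is a family of functions $\kappa_x:\N\to\{0,1\}$. Site $x$ is \textbf{stable} for $u$ if
\[
\eta(x)+\Phi u(x)\le\kappa_x(u(x)),
\]
and a half-toppling is \textbf{legal} if it takes place at a currently unstable site. We use three rules:
\begin{itemize}
\item the \textbf{sandpile rule} with initial parities $\omega(x)\in\{0,1\}$, in which $\kappa_x(k)=1$ exactly when the current parity $\omega(x)+k$ is even;
\item \textbf{IDLA} (internal diffusion limited aggregation), in which $\kappa\equiv1$;
\item the \textbf{emptying rule}, in which $\kappa\equiv0$.
\end{itemize}
The sandpile rule is meant unless another is named. Legal IDLA moves are legal for every rule.

To \textbf{stabilize} a finite set $V$ is to perform legal half-topplings in $V$ until none remain. This ends a.s., because the particles follow random walks stopped outside $V$. We recall the least action principle \cite{FLP10,RS12} in the form we need.

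\begin{lemma}\label{lem:lap}
Fix a rule, a configuration $\eta$ and a finite set $V$.
\begin{enumerate}[(i)]
\item If all sites of $V$ are stable for $w:\Z^d\to\N$, then every legal sequence in $V$ has odometer at most $w$. Hence the odometer $u_V$ of the stabilization does not depend on the order of the moves. It is nondecreasing in $V$ and $\eta$, and nonincreasing in $\kappa$.
\item Let $Q\subset V$. Then $u_V|_Q$ is the odometer that stabilizes $Q$ starting from $\eta$ together with all the particles that $u_V$ sends from $V\setminus Q$ into $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $u\le w$ and $u(x)=w(x)$ for some $x\in V$, then $\Phi u(x)\le\Phi w(x)$, so $x$ is stable for $u$. Thus a legal sequence never exceeds $w$, and (i) follows. In (ii), the stabilizing odometer $u'$ of $Q$ is at most $u_V|_Q$ by (i). Replacing $u_V|_Q$ by $u'$ keeps all of $V$ stable, since sites outside $Q$ receive no more particles than before. So (i) also gives $u_V|_Q\le u'$.
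\end{proof}

The SSM corresponds to $\omega\equiv0$. In that case a toppling is a pair of legal half-topplings, so $u_V$ is twice the usual odometer. The link with the continuous-time process is the following.

\begin{lemma}[{\cite[Lemma 4]{RS12}}]\label{lem:01}
If $\eta_0$ is stationary and ergodic with finite mean, then
\[
\P(\text{the system stays active})=\P\big(\sup\nolimits_Vu_V(0)=\infty\big)\in\{0,1\}.
\]
\end{lemma}

We often use the Markov property of the stacks. Suppose a procedure chooses its moves, and when to stop, from the instructions already used and from data independent of the stacks. Then the unused instructions form i.i.d.\ stacks independent of everything seen so far.

\subsection{Fresh sets and random walk parities}

A finite set is \textbf{full} if it has exactly one particle at each site. It is \textbf{fresh} if moreover its parities are i.i.d.\ uniform and its unused stacks are i.i.d.\ and independent of the parities.

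\begin{lemma}[\cite{CF26}]\label{lem:fresh}
Stabilizing a fresh set $V$ produces a sample from $\pi_V$. If particles are added to a fresh set and removed by IDLA, the result is fresh and independent of the instructions used. This remains true if the additions depend on instructions already used.
\end{lemma}

The first sentence is the exact sampling theorem of \cite{CF26}. The rest is the observation behind it: IDLA never consults the parities, so it shifts a uniform vector by an independent one.

The SSM starts from even parities, so we must randomize them. Let $Q$ be a cube of side $\ell$. Let $h$ be the minimum over $x,y\in Q$ of the probability that a walk from $x$ visits $y$ before leaving $Q$. Then
\begin{equation}\label{eq:hit}
h\ge c\,\ell^{-3d}.
\end{equation}
To see this, run the walk in continuous time with independent coordinates. With $\theta=\pi/(\ell+1)$, the killed kernel of one coordinate is $\frac2{\ell+1}\sum_{k=1}^\ell e^{-(1-\cos k\theta)t}\sin(k\theta i)\sin(k\theta j)$. Since $|\sin k\alpha|\le k|\sin\alpha|$, the first term dominates at $t=C\ell^2$ for large $C$, and the kernel is then at least $c\ell^{-3}$.

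\begin{lemma}\label{lem:parity}
Run $N$ independent walks from $o\in Q$ until they leave $Q$. Let $W(x)$ be the total number of steps taken from $x$, modulo $2$.
\begin{enumerate}[(a)]
\item If $\ell$ is large and $N=\ell^{5d}$, then $W$ takes each value with probability at most $3\cdot2^{-|Q|}$.
\item Fix $Q$ and $\epsilon>0$. For all large $N$, given the exit points, $W|_{Q\setminus\{o\}}$ takes each value with probability between $(1-\epsilon)2^{1-|Q|}$ and $(1+\epsilon)2^{1-|Q|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\sigma\in\{\pm1\}^Q$, give a path the sign obtained by multiplying $\sigma$ over its visits to $Q$. Let $z_\sigma(x)$ be the expected sign of a walk from $x$. These are the signed harmonic functions of \cite{CKSU26}. If $\sigma$ is not constant, pick neighbors $y,y'\in Q$ with $\sigma(y)\ne\sigma(y')$. Inserting the detour $y\to y'\to y$ in a path reverses its sign.

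A walk from $y$ begins with this detour with probability $p=(2d)^{-2}$, so $(1+p)|z_\sigma(y)|\le1-p$. By the strong Markov property, $|z_\sigma(o)|\le1-ph$. Fourier inversion gives
\[
\P(W=w)\le2^{-|Q|}\sum_\sigma|z_\sigma(o)|^N\le2^{-|Q|}\big(2+2^{|Q|}e^{-phN}\big),
\]
and (a) follows from \eqref{eq:hit}.

The nontrivial characters in (b) are the nonconstant $\sigma$ with $\sigma(o)=1$. By the detour, each exit point is reached by paths of both signs, so the conditional expected sign has modulus less than one. The walks remain independent given their exit points, and (b) follows by Fourier inversion.
\end{proof}

\subsection{Outline}

Both upper bounds are proved by showing that dense configurations are exponentially unlikely under $\pi_V$. In Section \ref{sec:count} we do this above explicit densities by counting odometers.

Sections \ref{sec:greedy} and \ref{sec:flows} are one-dimensional. In Section \ref{sec:greedy} we define $\rho_*$ as the best rate at which a greedy toppling procedure can store particles. The procedure gives $S_n/n\to\rho_*$ and fixation below $\rho_*$. In Section \ref{sec:flows} we deduce an exponential bound above $\rho_*$ from a single block estimate, Lemma \ref{lem:sbe}.

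In Section \ref{sec:indep} we show, in any dimension, that such an exponential bound lets an active region grow forever, and we prove the three theorems. Section \ref{sec:sbe} contains the proof of Lemma \ref{lem:sbe}.

\section{Counting odometers}\label{sec:count}

Let $P_V$ be the transition matrix of simple random walk restricted to $V$, and let
\[
Z_V:=\sum_{v\in(2\N)^V}\P(\Phi v=0\text{ on }V)\ \ge1 .
\]

\begin{proposition}\label{prop:count}
For every finite $V\subset\Z^d$ and every $\tau\in\{0,1\}^V$,
\[
\pi_V(\tau)\le\frac{1}{2^{|V|}\det(\Id-P_V)\,Z_V}.
\]
\end{proposition}

\begin{proof}
For $v\in\N^V$, the probability that $\Phi v=0$ on $V$ is the coefficient of $\prod_yz_y^{v(y)}$ in $\prod_x\big(\sum_yP_V(x,y)z_y\big)^{v(x)}$. MacMahon's master theorem \cite{Mac15} says that these coefficients, weighted by $t^{|v|}$, sum to $1/\det(\Id-tP_V)$. As $P_V$ has spectral radius less than one, we may put $t=1$. This is the case $g=0$ of
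\begin{equation}\label{eq:macmahon}
\sum_{u\in\N^V}\P(g+\Phi u=0\text{ on }V)=\frac1{\det(\Id-P_V)},\qquad g\in\N^V.
\end{equation}
For general $g$, let $u^0$ stabilize $g$ under the emptying rule. By Lemma \ref{lem:lap}, the solutions $u$ are exactly the sums $u^0+v$ with $v\in\N^V$ and $\Phi'v=0$ on $V$, where $\Phi'$ is built from the unused instructions. The Markov property gives \eqref{eq:macmahon}.

Now let $V$ be fresh with parities $\omega$. Let $\mathcal N$ count the $u\in\N^V$ such that $1+\Phi u=\tau$ on $V$ and $u\equiv\omega\pmod2$. Since $\omega$ is uniform and independent of the stacks, \eqref{eq:macmahon} with $g=1-\tau$ gives
\[
\E\mathcal N=2^{-|V|}/\det(\Id-P_V).
\]
On the other hand, all parities are even after stabilization. At an occupied site this is the definition of stability, and an empty site lost its last particle in a move from odd to even parity. So if the stabilization ends at $\tau$, then $\mathcal N$ counts $u_V+v$ for every $v\in(2\N)^V$ that has no net effect on $V$ in the unused stacks. By Lemma \ref{lem:fresh} and the Markov property, $\E\mathcal N\ge\pi_V(\tau)Z_V$.
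\end{proof}

Set $\bar\rho_1:=39/40$.

\begin{corollary}\label{cor:explicit}
Let $d\ge1$ and $\bar\rho_d<\rho<1$. There is $c>0$ such that $\pi_Q(|\tau|>\rho|Q|)\le e^{-c|Q|}$ for all large cubes $Q\subset\Z^d$.
\end{corollary}

\begin{proof}
At most $e^{H(\rho)|Q|}$ configurations have $|\tau|>\rho|Q|$, where $H(\rho)=-\rho\log\rho-(1-\rho)\log(1-\rho)$. We compare this with Proposition \ref{prop:count}.

\textbf{Case I}: $d=1$ and $Q=\{1,\dots,n\}$. Here $2^n\det(\Id-P_Q)=n+1$. An odometer $v$ has $\Phi v=0$ on $Q$ exactly when no particle leaves $Q$ and each edge is crossed equally often in both directions. Such a $v$ is even exactly when all the crossing numbers are even. Therefore $Z_Q=\mathsf T^n(0,0)$, where
\[
\mathsf T(i,j):=\binom{2i+2j}{2i}4^{-i-j},\qquad i,j\in\N .
\]
For $\psi(i)=2^{-i}$ we have $\langle\psi,\psi\rangle=4/3$ and
\[
\langle\psi,\mathsf T\psi\rangle=1+\sum_{k\ge1}2^{2k-1}8^{-k}=3/2 .
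\]
The finite truncations of $\mathsf T$ are symmetric with positive entries, and the Rayleigh quotients of the truncations of $\psi$ tend to $9/8$. By the Perron--Frobenius theorem, $\liminf Z_Q^{1/n}\ge9/8$. This suffices because
\[
H(39/40)\le(1+\log40)/40<0.1173<\log(9/8).
\]

\textbf{Case II}: $d\ge2$. Let $p^{(d)}_k$ be the $k$-step return probability on $\Z^d$, and put $\theta_d=\sum_{k\ge1}p_k^{(d)}/k$. Then
\[
-\log\det(\Id-P_Q)=\sum_{k\ge1}\operatorname{tr}(P_Q^k)/k\le\theta_d|Q|,
\]
so it suffices to check that $\log2-H(\rho)>\theta_d$. We use the classical values $\theta_1=\log2$ and $\theta_2=\log4-4G/\pi<0.2201$, where $G$ is Catalan's constant; see \cite{Lyo05}.

Each step of the walk has a sign and an independent coordinate. A return requires the signs to sum to zero, and given all the other choices, at most one coordinate works for the last step. So $p_k^{(d)}\le p_k^{(1)}/d$ and $\theta_d\le(\log2)/d$. Since $\log2-H(\rho)\ge2(\rho-\frac12)^2$, this handles $\rho>\frac12+\sqrt{\log2/(2d)}$.

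Also $p^{(d)}_{2k}=\E\big[(\frac1d\sum_{i\le d}\cos U_i)^{2k}\big]$ for independent uniform angles $U_i$. Averaging over pairs of coordinates, Jensen's inequality gives $p_{2k}^{(d)}\le p_{2k}^{(2)}$, so $\theta_d\le\theta_2$. Since $\log2-H(0.82)>0.221$, this handles $\rho>0.82$.
\end{proof}

\section{Greedy toppling procedure}\label{sec:greedy}

In this section $d=1$. We construct stable odometers from left to right, storing as many particles as we can in each block.

\subsection{Blocks and their gain}

A \textbf{block} is an interval of $m$ sites together with its configuration, parities and stacks. Giving it \textbf{input} $(a,b)$ means adding $a$ particles at its leftmost site and $b$ at its rightmost site. Let $L(a,b)$, $R(a,b)$ and $S(a,b)$ be the numbers of particles that exit left, exit right and stay when the block is then stabilized. Let $L^\circ(a,b)$ and $R^\circ(a,b)$ be the exit counts under IDLA. By Lemma \ref{lem:lap}, all four exit counts are nondecreasing in $a$ and $b$. If primes refer to the block left behind by IDLA with input $(a,b)$, then
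\begin{equation}\label{eq:restart}
\begin{aligned}
L(a+a',b+b')&=L^\circ(a,b)+L'(a',b'),\\
R(a+a',b+b')&=R^\circ(a,b)+R'(a',b'),\\
S(a+a',b+b')&=S'(a',b').
\end{aligned}
\end{equation}
Under IDLA in a full block every input particle exits. Each one \textbf{crosses}, meaning that it exits at the opposite end, independently with probability $1/(m+1)$.

The \textbf{gain} of a full block is
\[
X:=\max\{b-R(0,b):\ b\in\N,\ L(0,b)\le m\}.
\]
The maximum is over an a.s.\ finite set containing $b=0$. Since $b-R(0,b)=S(0,b)+L(0,b)-m$, we have $|X|\le m$. Let $X_m$ be the gain of a fresh block of length $m$, and define
\begin{equation}\label{eq:rho}
\rho_*:=\sup_{m\ge1}\E X_m/m .
\end{equation}

\begin{lemma}\label{lem:34}
We have $\rho_*\ge\E X_1\ge3/4$.
\end{lemma}

\begin{proof}
Consider a single site with parity $\omega$, whose first left instruction has index $t$. If $b+\omega$ is even, then input $(0,b)$ uses exactly $b$ instructions and leaves one particle. If $t+\omega$ is even, $b=t$ shows that $X=1$. If $t+\omega$ is odd and instruction $t+1$ points right, $b=t+1$ shows that $X=1$. These cases have total probability $3/4$. In the remaining case, $b=t-1$ shows that $X\ge0$.
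\end{proof}

\subsection{Greedy dynamics}

Fix $m$, a configuration $\eta\ge0$, and blocks $I_k=\{(k-1)m+1,\dots,km\}$ for $k\ge1$. Fix also a threshold $N\in\N$, with $N\ge1$ unless all blocks start full. Starting from $(a_0,b_0)\in\N^2$, the procedure produces pairs $(a_k,b_k)$. Here $a_k$ is the number of particles sent from $I_k$ to $I_{k+1}$, and $b_k$ is the number that $I_k$ can accept in return. Write $f_k=b_k-a_k$. Step $k$ acts on $I_k$ as follows.

\begin{enumerate}[(G1)]
\item Run IDLA with input $(a_{k-1},0)$. Set
\[
B_k:=R^\circ(a_{k-1},0),\qquad D_k:=b_{k-1}-m-L^\circ(a_{k-1},0).
\]
If $D_k<N$, the procedure \textbf{fails} and stops.
\item Feed particles at the right end one at a time, running IDLA, until $D_k$ of them have crossed. The block is now full, because either it started full or some particle crossed it without finding an empty site.
\item Let $X^{(k)}$ be the gain of this full block. Feed the smallest number of further particles that attains the gain, and stabilize with the sandpile rule. Let $b_k$ be the total number fed at the right end, and let $a_k=R(a_{k-1},b_k)$.
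\end{enumerate}

We record three facts.

\begin{enumerate}[(F1)]
\item We have $f_k=f_{k-1}-\eta(I_k)+X^{(k)}$. Indeed, after (G2) the block holds $m$ particles and $b_{k-1}-m$ have exited left. So the net number that have entered on the right is $f_{k-1}-\eta(I_k)$, and (G3) adds $X^{(k)}$ to it.
\item We have $a_k\ge B_k$. By conservation of mass, $D_k\ge f_{k-1}+B_k-m-\eta(I_k)$, and $D_k=f_{k-1}+B_k-m$ if $I_k$ starts full.
\item The block $I_k$ emits at most $b_{k-1}$ particles to the left. Hence, if the odometers of the completed steps are put together and site $0$ sends at most $a_0$ particles to the right, then all sites of the completed blocks are stable.
\end{enumerate}

\subsection{The stationary density}

Write $L_n,R_n,S_n$ for the exit counts and the number of remaining particles of a fresh block of length $n$ with no input. By Lemma \ref{lem:fresh}, this agrees with the earlier meaning of $S_n$.

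\begin{lemma}\label{lem:outflow}
If $\gamma>(1-\rho_*)/2$, then $\P(L_n\le\gamma n)\to1$.
\end{lemma}

\begin{proof}
Choose $m$ with $q:=1-\E X_m/m<2\gamma$. Constants below may depend on $m$ and $\gamma$. Run the procedure on $k_n=\lceil n/m\rceil$ independent fresh blocks, with $N=0$ and $(a_0,b_0)=(0,\lfloor\gamma n\rfloor)$. Let $T$ be the number of completed steps. If $T=k_n$, then $L_n\le b_0$ by (F3) and Lemma \ref{lem:lap}. So we must show that failure is unlikely.

Given the earlier steps and success in (G1), $X^{(k)}$ has the law of $X_m$ by Lemma \ref{lem:fresh}. By (F1) we have $|f_k-f_{k-1}|\le2m$ and $|f_k|\le Cn$, and the law of large numbers gives
\begin{equation}\label{eq:flux}
f_k=\gamma n-qkm+o(n).
\end{equation}
Error terms in this proof are in probability, uniformly over $k\le T$.

Write $a_k=B_k+Y_k+Y_k'$, where $Y_k$ and $Y_k'$ count the right exits in (G2) and (G3). Given the earlier steps, $B_k$ is binomial with parameters $a_{k-1}$ and $1/(m+1)$. Given also $D_k\ge0$, the variable $Y_k$ is negative binomial with mean $mD_k$ and variance $m(m+1)D_k$. The conditional mean of $Y_k'$ is at most $m+(m+1)^2$, since (G3) feeds fewer particles than IDLA needs to produce $m+1$ crossings. As $D_k\le B_k+Cn$, we get
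\[
\E[a_k;\,T\ge k]\le\E[a_{k-1};\,T\ge k-1]+Cn,
\]
and so $\E[a_k;\,T\ge k]\le Cn^2$.

If step $k$ is attempted, put
\[
\Delta_k:=(m+1)B_k-a_{k-1}+(Y_k-mD_k)1\{D_k\ge0\},
\]
and otherwise put $\Delta_k=0$. These are martingale differences with conditional variance at most $C(a_{k-1}+n)$. Their total variance is at most $Cn^3$, so by Doob's inequality their partial sums are $o(n^2)$. For $k\le T$, (F2) gives
\[
a_k-a_{k-1}=m(f_{k-1}-m)+Y_k'+\Delta_k .
\]
Summing, and using \eqref{eq:flux} and $Y_k'\ge0$, we find
\begin{equation}\label{eq:parabola}
a_k\ge\gamma nkm-q(km)^2/2-o(n^2)\ge(\gamma-q/2)nkm-o(n^2).
\end{equation}

By (F2), step $k+1$ can fail only if $f_k<m$ and $B_{k+1}\le Cn$. For large $n$ the first condition forces $km\ge\gamma n/3$. By \eqref{eq:parabola}, with probability tending to one, all such $k\le T$ have $a_k\ge cn^2$. Finally, a binomial tail bound shows that the probability that some $k$ has both $a_k\ge cn^2$ and $B_{k+1}\le Cn$ tends to zero.
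\end{proof}

\begin{proposition}\label{prop:lln}
Both $X_n/n$ and $S_n/n$ converge to $\rho_*$ in probability.
\end{proposition}

\begin{proof}
Fix an integer $j\in[0,n]$. In a fresh block of length $n$, let $b$ be the first value with $L^\circ(0,b)=n-j$. By \eqref{eq:restart},
\[
L(0,b)=n-j+L'(0,0),\qquad b-R(0,b)=n-j-R'(0,0),
\]
and the primed block is fresh. Hence for every $t$,
\begin{equation}\label{eq:compare}
\P(X_n\ge t)\ge\P(L_n\le j,\ n-j-R_n\ge t).
\end{equation}

Take $\gamma$ slightly above $(1-\rho_*)/2$. By Lemma \ref{lem:outflow} and symmetry, $L_n,R_n\le\gamma n$ with probability tending to one. On that event $S_n\ge(1-2\gamma)n$. By \eqref{eq:compare} with $j=\lfloor\gamma n\rfloor$, also $\P(X_n\ge(1-2\gamma)n)\to1$. This proves both lower bounds. Since $|X_n|\le n$ and $\E X_n\le\rho_*n$, it follows that $X_n/n\to\rho_*$.

For $\epsilon>0$, cover $[0,n]$ by $O(1/\epsilon)$ intervals $[j-\epsilon n,j]$ with integers $j\in[0,n]$. If $L_n$ lies in such an interval, then $n-j-R_n\ge S_n-\epsilon n$. By \eqref{eq:compare},
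\[
\P\big(S_n\ge(\rho_*+2\epsilon)n\big)\le O(1/\epsilon)\,\P\big(X_n\ge(\rho_*+\epsilon)n\big)\to0.\qedhere
\]
\end{proof}

\subsection{Fixation}

We now run the procedure from even parities, using the crossings in (G2) to randomize them.

\begin{proposition}\label{prop:fix}
If $\eta$ is stationary and ergodic on $\Z$ with mean $\mu<\rho_*$, then the SSM started from $\eta$ locally fixates a.s.
\end{proposition}

\begin{proof}
Condition on $\eta$, which we may assume has asymptotic density $\mu$ on both half-lines. By Proposition \ref{prop:lln}, choose $m\ge2$ with $3\,\E|X_m-\rho_*m|\le(\rho_*-\mu)m/2$. Choose $N\ge1$ so that Lemma \ref{lem:parity}(b) holds with $\epsilon=1/2$ for $N-1$ or more walks from the right end of a block. Run the procedure with a large $a_0$ and with $b_0=a_0-\eta(0)$.

Consider a step that passes (G1). After the first crossing in (G2) the block is full, and the later particles perform independent walks. Their exit sides determine how many of them are used, and this number is at least $N-1$. By Lemma \ref{lem:parity}(b), each parity vector has conditional probability at most $3\cdot2^{-m}$ at the end of (G2). So the conditional law of $X^{(k)}$ is at most three times the law of $X_m$, and its conditional mean is at least $(\rho_*+\mu)m/2$.

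From a failed step onward, set $X^{(k)}=m$ and define $f_k$ by (F1). By Azuma's inequality there is $k_0$, depending on $\eta$ but not on $a_0$, such that with probability at least $0.9$,
\[
f_{k-1}-\eta(I_k)=\sum_{j<k}X^{(j)}-\eta([0,km])\ge N+m\qquad\text{for all }k>k_0 .
\]
On this event, (F2) shows that no step after $k_0$ fails. For $k\le k_0$, the quantity $f_{k-1}$ is bounded below independently of $a_0$. In each block $R^\circ(a,0)\uparrow\infty$ a.s.\ as $a\to\infty$, and $a_k\ge B_k$. So by (F2) and induction, the first $k_0$ steps succeed with probability tending to one as $a_0\to\infty$. Thus there is $A\ge\eta(0)$ such that for every $a_0\ge A$, the procedure never fails with probability at least $0.8$. Enlarging $A$, the same holds for the mirror procedure on the negative half-line.

Choose $U$ so that, with probability at least $0.9$, at least $A$ of the first $U$ instructions at the origin point in each direction. Use these two counts as the values of $a_0$ on the two sides. With probability at least $1/2$, both counts are at least $A$ and neither procedure fails. Let $w$ be the combined odometer, with $w(0)=U$. By (F3), every site other than $0$ is stable for $w$, and
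\[
\eta(0)+\Phi w(0)\le\eta(0)-U+(U-2\eta(0))\le0 .
\]
By Lemma \ref{lem:lap}, $u_V(0)\le U$ for every finite $V$. Lemma \ref{lem:01} completes the proof.
\end{proof}

\section{Coarse-grained particle flows}\label{sec:flows}

We remain in dimension one. The goal of this section is an exponential form of the upper bound in Proposition \ref{prop:lln}.

\begin{proposition}\label{prop:tail}
For each $\rho>\rho_*$ there is $m$ such that $\P(S_n>\rho n)\le(n+1)e^{-n/m}$ for all multiples $n$ of $m$.
\end{proposition}

We record the inputs of each block to precision $m^2$ and the net flow to precision $m$. At this resolution the entropy per block is bounded independently of $m$. For a fresh block of length $m$ and for $\lambda>0$, $\alpha,\beta\in\N$ and $\phi\in\Z$, define
\[
\mathcal W(\alpha,\beta,\phi):=\max\Big\{e^{\lambda S(a,b)/m}:\ (a-\alpha,b-\beta)\in[0,2m^2]^2,\ |L(a,b)-a-\phi|\le m\Big\},
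\]
with $\max\emptyset=0$. The following single block estimate is proved in Section \ref{sec:sbe}.

\begin{lemma}\label{lem:sbe}
For every $\lambda>0$ and all sufficiently large $m$,
\[
\sup_{\alpha,\phi}\ \sum_{\beta\in m^2\N}\E\,\mathcal W(\alpha,\beta,\phi)\le55\,e^{\lambda\rho_*}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:tail}]
Let $\lambda=6/(\rho-\rho_*)$, take $m$ from Lemma \ref{lem:sbe}, and stabilize a fresh interval $I_1\cup\dots\cup I_k$ of length $n=km$. For $0\le i\le k$, let $a_i$ count the jumps from $im$ to $im+1$, let $b_i$ count the reverse jumps, and put $f_i=b_i-a_i$. Then $a_0=0$ and $0\le b_0\le n$. By Lemma \ref{lem:lap}(ii), the outcome in $I_i$ is that of the input $(a_{i-1},b_i)$. In particular, that block satisfies
\[
L(a_{i-1},b_i)-a_{i-1}=f_{i-1},\qquad f_{i-1}-f_i=m-S(a_{i-1},b_i)\in[0,m].
\]
Define the coarse variables
\[
\beta_i=m^2\lfloor b_i/m^2\rfloor,\qquad\phi_i=m\lceil f_i/m\rceil,\qquad\alpha_i=(\beta_i-\phi_i)^+ .
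\]
Both $a_i-\alpha_i$ and $b_i-\beta_i$ lie in $[0,2m^2]$. Writing $\mathcal W_i$ for the function $\mathcal W$ of block $I_i$, we obtain
\[
e^{\lambda S_n/m}\le\prod_{i=1}^k\mathcal W_i(\alpha_{i-1},\beta_i,\phi_{i-1}).
\]

We bound the right side by its sum over all deterministic choices of the coarse variables. Since $b_0$ determines $(\beta_0,\phi_0)$ and $\phi_{i-1}-\phi_i\in\{0,m\}$, there are at most $(n+1)2^k$ choices of $(\beta_0,\phi_0,\dots,\phi_k)$. For deterministic arguments the $k$ factors are independent. Take expectations and sum over $\beta_k,\beta_{k-1},\dots,\beta_1$ in that order, applying Lemma \ref{lem:sbe} each time. This gives
\[
\E e^{\lambda S_n/m}\le(n+1)\big(110\,e^{\lambda\rho_*}\big)^k .
\]
By Markov's inequality, $\P(S_n>\rho n)\le(n+1)(110e^{-6})^k\le(n+1)e^{-k}$.
\end{proof}

\section{Independent starting configurations}\label{sec:indep}

We return to general $d$ and to the initial parities $\omega\equiv0$. The main result of this section turns bounds on $\pi_Q$ into activity.

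\begin{proposition}\label{prop:active}
Suppose that for some $\rho,c>0$ and $m\ge1$,
\begin{equation}\label{eq:hyp}
\pi_Q(|\tau|>\rho|Q|)\le e^{-c|Q|}
\end{equation}
for all large cubes $Q\subset\Z^d$ whose side is a multiple of $m$. If $\eta$ is i.i.d.\ with finite mean greater than $\rho$ and $\P(\eta(0)\ge2)>0$, then the SSM started from $\eta$ stays active a.s.
\end{proposition}

We stabilize larger and larger balls. A large odometer forces small cubes to end with density at most $\rho$. The resulting loss of mass makes the odometer large in the next ball.

\subsection{Cubes with a large input}

\begin{lemma}\label{lem:pile}
Let $Q$ be a cube of large side $\ell$, and let $\eta\ge0$ be a deterministic configuration with more than $2\ell^{5d}$ particles at some $o\in Q$. The stabilization of $\eta$ in $Q$ ends in any given set $\mathcal A$ with probability at most $3\pi_Q(\mathcal A)+e^{-|Q|}$.
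\end{lemma}

\begin{proof}
Let $N=\ell^{5d}$. Release $N$ particles from $o$ one at a time, each walking until it finds an empty site or leaves $Q$. While an empty site exists, each walk fills some site with probability at least $h$. By \eqref{eq:hit} we have $Nh\ge c\ell^{2d}$, so an empty site remains with probability at most $e^{-|Q|}$.

If none remains, walk all surplus particles out of $Q$, saving $N$ particles at $o$ for last. All these moves are legal for IDLA. The cube is now full, and by Lemma \ref{lem:parity}(a) the law of its parities is at most three times the uniform law. Apply Lemma \ref{lem:fresh}.
\end{proof}

\subsection{Green function estimates}

Let $V_r=\{x\in\Z^d:|x|<r\}$ be the Euclidean ball of integer radius $r\ge2$. For $x\in V_r$, let $g_x(y)$ be the expected number of visits to $y$ by a walk from $x$ before it leaves $V_r$. Write $P$ for averaging over neighbors and $\nabla_e$ for the difference along an edge $e$. Then $g_x-Pg_x=\delta_x$ on $V_r$, and $g_x=0$ elsewhere.

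\begin{lemma}\label{lem:green}
For $x\in V_r$ and $0<s<r$, with $C$ depending only on $d$:
\begin{enumerate}[(i)]
\item $r^2-|x|^2\le\sum_yg_x(y)\le(r+1)^2$;
\item $\sum_{|y|\ge r-s}g_x(y)\le2d(s+1)^2$;
\item $\sum_e(\nabla_eg_x)^2\le Cr$ and $\sum_e|\nabla_eg_x|\le Cr\sqrt{\log r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is optional stopping for the function $|y|^2$.

For (ii), let $\psi(y)=((|y|-r+s)^+)^2$. This function is convex, so $P\psi\ge\psi$. For $t,a\ge0$ we have $(t+a)^2+((t-a)^+)^2\ge2t^2+a^2$. Together with $|y+z|\ge|y|+z\cdot y/|y|$, this gives $P\psi(y)-\psi(y)\ge1/(2d)$ when $|y|\ge r-s$. Since $\psi\le(s+1)^2$ at the exit point, optional stopping gives (ii).

For (iii), summation by parts gives $\sum_e\nabla_eg_x\nabla_e\psi=2d\,\psi(x)$ whenever $\psi$ vanishes off $V_r$. Watching only the first coordinate shows that $g_x(x)\le dr$, so the choice $\psi=g_x$ gives the first bound. Now take $\psi=\log(1+r^dg_x)$, and for $e=\{y,z\}$ put $w_e=g_x(y)+g_x(z)+2r^{-d}$. The inequality $(a-b)(\log a-\log b)\ge(a-b)^2/(a+b)$ gives $\sum_e(\nabla_eg_x)^2/w_e\le C\log r$. By (i), the sum of $w_e$ over edges meeting $V_r$ is at most $Cr^2$. The second bound follows from the Cauchy--Schwarz inequality.
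\end{proof}

Let $u_r$ and $\tau_r$ be the odometer and final configuration of the stabilization of $V_r$. We relate them by weighting particles with the Green function, as is standard for IDLA \cite{LBG92}.

\begin{lemma}\label{lem:mart}
Let $K\ge1$, let $0\le\eta\le K$ be deterministic, and let $r$ be large in terms of $K$ and $d$. With probability at least $1-e^{-c\sqrt r}$, where $c=c(K,d)>0$, all $x\in V_r$ satisfy
\[
\sum_yg_x(y)\big(\eta(y)-\tau_r(y)\big)-r^{7/4}\le u_r(x)\le2Kr^2 .
\]
\end{lemma}

\begin{proof}
Perform legal half-topplings according to a fixed priority order. Let $v_t$ be the odometer after $t$ moves. Stop when $V_r$ is stable or when $\max v_t$ reaches $2Kr^2$. For each $x$,
\[
M_t^x:=v_t(x)+\sum_yg_x(y)\,\Phi v_t(y)
\]
is a martingale, because a jump from $y$ to $z$ changes it by $g_x(z)-Pg_x(y)$. By Lemma \ref{lem:green}(iii), its increments are at most $C\sqrt r$ and its predictable quadratic variation is at most $CKr^3$. By Freedman's inequality \cite{Fre75} and a union bound, $|M_t^x|\le r^{7/4}$ for all $x$ and $t$ with probability at least $1-e^{-c\sqrt r}$.

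On this event, $\Phi v_t\ge-\eta$ implies $v_t(x)\le K(r+1)^2+r^{7/4}<2Kr^2$. So the process runs until $V_r$ is stable, and both inequalities follow.
\end{proof}

\subsection{Stabilization on nested balls}

\begin{proof}[Proof of Proposition \ref{prop:active}]
By monotonicity we may replace $\eta$ by $\min(\eta,K)$, where the integer $K\ge2$ is large enough that the mean still exceeds $\rho$. Fix $\gamma\in(0,1)$ with $\rho+\gamma<\E\eta(0)$, and put $\delta=\gamma/(128d)$. For each $r$, tile $\Z^d$ by cubes of side $\ell=m\lceil r^{1/(10d)}\rceil$, which we call $r$-cubes.

For a large $r_0$, consider two conditions on $\eta$:
\begin{itemize}
\item $\eta\ge2$ on $V_{r_0}$;
\item $\eta(Q)\ge(\rho+\gamma)|Q|$ for all $r\ge r_0$ and all $r$-cubes $Q\subset V_r$.
\end{itemize}
The first has positive probability, and so does the second by Hoeffding's inequality. Both are increasing, so by Harris's inequality they hold together with positive probability. Fix such an $\eta$. The estimates below are uniform in this choice.

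Call $r$ \textbf{good} if the stacks satisfy the following.
\begin{enumerate}[(E1)]
\item The conclusion of Lemma \ref{lem:mart} holds.
\item At each site of $V_r$, at least $r/(4d)$ of the first $r$ instructions point to each neighbor.
\item Let $Q\subset V_r$ be any $r$-cube. Let $\zeta:Q\to\{0,\dots,r^3\}$ be any function supported on the inner boundary of $Q$ with $\max\zeta>2\ell^{5d}$. Then stabilizing $\eta+\zeta$ in $Q$ leaves at most $\rho|Q|$ particles.
\end{enumerate}
There are $\exp(O(\ell^{d-1}\log r))=e^{o(\ell^d)}$ pairs $(Q,\zeta)$. By Lemma \ref{lem:pile} and \eqref{eq:hyp}, (E3) fails with probability at most $e^{-c'\ell^d}$. So the failure probabilities of all three events are summable in $r$. If $r_0$ is large, then with probability at least $1/2$ every $r\ge r_0$ is good. On this event we prove by induction on $r\ge r_0$ that
\begin{equation}\label{eq:induct}
u_r(x)\ge r+1\qquad\text{whenever }|x|\le(1-\delta)r .
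\end{equation}
For such $x$ we have $\sum_yg_x(y)\ge\delta r^2$. When $r=r_0$ we have $\eta-\tau_r\ge1$ on $V_r$, so (E1) gives \eqref{eq:induct}.

Suppose that \eqref{eq:induct} holds for $r-1$. Let $Q$ be an $r$-cube contained in $\{|y|\le(1-2\delta)r\}$. Every outer neighbor $y$ of $Q$ has $u_r(y)\ge u_{r-1}(y)\ge r$. By (E2), some site of $Q$ receives at least $r/(4d)>2\ell^{5d}$ particles from outside $Q$. By (E1), no site receives more than $r^3$. So Lemma \ref{lem:lap}(ii) and (E3) give $\tau_r(Q)\le\rho|Q|$.

The function $F=\eta-\tau_r-\gamma$ therefore has nonnegative sum over $Q$, and $|F|\le K$. The oscillation of $g_x$ on $Q$ is at most $\sum_{e\subset Q}|\nabla_eg_x|$, so
\[
\sum_{y\in Q}g_x(y)F(y)\ge-K\ell^d\sum_{e\subset Q}|\nabla_eg_x| .
\]
These cubes cover $\{|y|<(1-3\delta)r\}$, and $F\ge-2$ on the rest of $V_r$. By (E1) and Lemma \ref{lem:green}, for $|x|\le(1-\delta)r$,
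\[
u_r(x)\ge\gamma\delta r^2-64d\delta^2r^2-CK\ell^dr\sqrt{\log r}-r^{7/4}=\tfrac12\gamma\delta r^2-o(r^2).
\]
This exceeds $r+1$ when $r_0$ is large, which proves \eqref{eq:induct}. Hence $u_r(0)\to\infty$ with positive probability, and Lemma \ref{lem:01} applies.
\end{proof}

\subsection{Fixation below one half}

\begin{proposition}\label{prop:half}
If $\eta$ is stationary and ergodic on $\Z^d$ with mean $\mu<1/2$, then the SSM started from $\eta$ locally fixates a.s.
\end{proposition}

\begin{proof}
Suppose not. By Lemma \ref{lem:01}, $u_V(0)\uparrow\infty$ a.s.\ as $V\uparrow\Z^d$. Fix $\epsilon\in(0,1)$, tile $\Z^d$ by cubes of side $\ell\ge2$, and mark the same corner of each. Take $N$ from Lemma \ref{lem:parity}(b). In each cube, use the stacks to force $N$ particles to walk from the marked site until they leave the cube, allowing the marked site to become negative. Let $w$ be the odometer of these moves. The new configuration $\eta'=\eta+\Phi w\ge-N$ is determined by $\eta$ and the exit points.

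From this state, stabilize a finite set $V$ using the emptying rule at marked sites and the sandpile rule elsewhere. Let $u'$ be the additional odometer and $\tau'$ the final configuration. By Lemma \ref{lem:lap}, $w+u'\ge u_V$. Hence $\P(u'(x)=0)\to0$ uniformly as the distance from $x$ to $V^c$ grows.

Fix an unmarked $x\in V$. Begin the stabilization with a weak stabilization \cite{ST18}, in which the rule at $x$ is replaced by $\kappa_x\equiv1$. If this ends without a particle at $x$, then $x$ has never moved a particle and the stabilization is complete, so $u'(x)=0$. If it ends with a particle and even parity at $x$, then $\tau'(x)=1$.

The weak stabilization is determined by $\eta$, the exit points, the unused stacks, and the parities of $w$ at unmarked sites other than $x$. Given these, $w(x)$ has either parity with probability at least $(1-\epsilon)/2$, by Lemma \ref{lem:parity}(b). Therefore
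\[
\P(\tau'(x)=1)\ge\tfrac{1-\epsilon}2\,\P(u'(x)>0).
\]
At every site of $V$ we have $\tau'\ge-N$, and $\tau'\ge0$ wherever $u'>0$. Letting $V$ grow through cubes, we get
\[
\tfrac{1-\epsilon}2(1-\ell^{-d})|V|-o(|V|)\le\E\tau'(V)\le\E\eta'(V)=\mu|V|+o(|V|).
\]
For small $\epsilon$ and large $\ell$ this contradicts $\mu<1/2$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:density}]
Define $\rho_*$ by \eqref{eq:rho}. By Proposition \ref{prop:tail}, condition \eqref{eq:hyp} holds for every $\rho>\rho_*$, so Proposition \ref{prop:active} gives part (a). Part (b) is Proposition \ref{prop:fix}. Thus $\mu_c(\Z)=\rho_*$, and Theorem \ref{thm:density} follows from Proposition \ref{prop:lln}. Finally, $\rho_*\ge3/4$ by Lemma \ref{lem:34}, while Proposition \ref{prop:lln} and Corollary \ref{cor:explicit} give $\rho_*\le39/40$.
\end{proof}

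\begin{proof}[Proof of Theorem \ref{thm:highd}]
Activity follows from Corollary \ref{cor:explicit} and Proposition \ref{prop:active}. Fixation is Proposition \ref{prop:half}.
\end{proof}

\section{Single block estimate}\label{sec:sbe}

It remains to prove Lemma \ref{lem:sbe}. We use only Sections \ref{sec:setup} and \ref{sec:greedy}. In a full block of length $m$, the quantity $L^\circ(a,b)-a=b-R^\circ(a,b)$ is nondecreasing in $b$ and nonincreasing in $a$. Also $0\le L-L^\circ\le m$ by \eqref{eq:restart}. Hence
\begin{equation}\label{eq:osc}
-R^\circ(A,0)\le L(a,b)-a\le m+L^\circ(0,A)\qquad\text{for }0\le a,b\le A .
\end{equation}

The first step is to make the law of large numbers uniform over inputs of order $m^2$. For a fresh block, let
\[
S^*:=\max\{S(a,b):0\le a,b\le2m^2\}.
\]

\begin{lemma}\label{lem:uniform}
For every $\delta\in(0,1/12]$, $\P\big(S^*>(\rho_*+6\delta)m\big)\to0$ as $m\to\infty$.
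\end{lemma}

\begin{proof}
By \eqref{eq:restart} and Lemma \ref{lem:fresh}, we may instead take the maximum over $a,b\in[m^2,3m^2]$. We reproduce all these inputs by adding only $O(m)$ particles to a slightly longer interval.

Let $s=\lfloor\delta m\rfloor$, and place the block $[1,m]$ inside a fresh interval $J=[1-s,m+s]$. For $i,j\in\N$, let $\tilde S(i,j)$ be the number of particles left when $J$ is stabilized with $i$ extra particles at $0$ and $j$ extra particles at $m+1$. Each $\tilde S(i,j)$ has the law of $S_{m+2s}$. Since the number of exiting particles is monotone,
\[
\tilde S(i,j)\le\tilde S(i',j')+(i-i')+(j-j')\qquad\text{for }i'\le i,\ j'\le j .
\]
Apply Proposition \ref{prop:lln} to the boundedly many pairs of multiples of $s$ in $[0,5m/\delta]^2$. With probability tending to one,
\begin{equation}\label{eq:grid}
\tilde S(i,j)\le(\rho_*+\delta)(m+2s)+2s\le(\rho_*+6\delta)m\qquad\text{for all }0\le i,j\le5m/\delta .
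\end{equation}

Given $a\in[m^2,3m^2]$, define an odometer on the left buffer $[1-s,0]$ as follows. First walk its $s$ particles out of it. Then add particles at $0$ and walk them out one at a time, until exactly $a$ particles in total have jumped to site $1$. Let $Y(a)$ be the total number that jumped to $-s$. Then $a+Y(a)-s$ particles were added, and the buffer ends empty.

The function $Y$ is nondecreasing, and each added particle reaches $-s$ with probability $1/(s+1)$. By the law of large numbers and \eqref{eq:osc}, with probability tending to one,
\[
\frac m{2\delta}\le Y(a)\le\frac{4m}\delta\quad\text{and}\quad|L(a,b)-a|\le5m\qquad\text{for all }a,b\in[m^2,3m^2].
\]
On this event,
\[
i:=a+Y(a)-s-L(a,b)\in[0,5m/\delta].
\]
Define an odometer on the right buffer, and a number $j$, symmetrically.

Combine the two buffer odometers with the odometer that stabilizes $[1,m]$ under input $(a,b)$. Apply the result to $J$ with $i$ extra particles at $0$ and $j$ at $m+1$. The block receives exactly the input $(a,b)$, and by the choice of $i$ and $j$ both buffers end empty. So all sites of $J$ are stable, and $S(a,b)$ particles remain. By Lemma \ref{lem:lap}, the true stabilization of $J$ loses no more particles than this odometer does. Hence $S(a,b)\le\tilde S(i,j)$, and \eqref{eq:grid} finishes the proof.
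\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sbe}]
For a fresh block, put
\[
\Gamma:=2m+L^\circ(0,2m^2)+R^\circ(2m^2,0).
\]
The last two terms are binomial, so $\Gamma/m\to6$ in $L^1$.

Fix $\alpha$ and $\phi$, and write $F(\beta)=L^\circ(\alpha,\beta)-\alpha$. Let $(S^*_\beta,\Gamma_\beta)$ be the pair $(S^*,\Gamma)$ of the block left behind by IDLA with input $(\alpha,\beta)$. By \eqref{eq:restart} and \eqref{eq:osc},
\[
\mathcal W(\alpha,\beta,\phi)\le e^{\lambda S_\beta^*/m}\,1\{|F(\beta)-\phi|\le\Gamma_\beta\}.
\]
By Lemma \ref{lem:fresh}, $(S^*_\beta,\Gamma_\beta)$ has the law of $(S^*,\Gamma)$ and is independent of $F(\beta)$.

Along $\beta\in m^2\N$, the process $F$ has i.i.d.\ binomial increments with parameters $m^2$ and $1/(m+1)$. These are nonnegative, and for large $m$ each is at least $m/2$ with probability at least $1/2$. So for $t\ge2m$,
\[
\sum_{\beta\in m^2\N}\P(|F(\beta)-\phi|\le t)\le2(4t/m+1)\le9t/m .
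\]
Combining the last two displays,
\[
\sum_{\beta\in m^2\N}\E\,\mathcal W(\alpha,\beta,\phi)\le9\,\E\big[e^{\lambda S^*/m}\,\Gamma/m\big].
\]
The right side does not depend on $\alpha$ or $\phi$. Since $S^*\le m$, Lemma \ref{lem:uniform} shows that its upper limit as $m\to\infty$ is at most $54e^{\lambda\rho_*}$.
\end{proof}

\end{document}
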